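\documentclass[11pt]{amsart}

\usepackage{amsthm, amsfonts, amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mainthm}{Theorem \ref{main}}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\z}{\mathbb{Z}}
\newcommand{\q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Sph}{\mathcal{S}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\Or}{\mathrm{O}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\arr}{\rightarrow}
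\newcommand{\Lt}{\otimes^{L}}

\begin{document}
\title[Hilbert's third problem]{Hilbert's third problem in dimension six, and up to a square in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that two polytopes in $\R^n$ have the same volume and Dehn invariants if and only
if their products with the unit square are scissors congruent. For even $n$ the unit
interval is enough. For $n=6$ no factor is needed, which settles the generalized third
problem of Hilbert in that dimension. The proof passes to the stable homology of the
orthogonal groups, splits off the classes carried by commuting rotations, and returns to a
fixed dimension by an explicit operator on polytopes.
\end{abstract}
\maketitle

\section*{Introduction}

Two polytopes $P,Q$ in $\R^n$ are scissors congruent, written $P\sim Q$, if they can be cut
into finitely many pairwise congruent polytopes. The known obstructions are the volume and
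the Dehn invariants. Let $\Sph_r$ be the abelian group generated by the convex polyhedral
cones in $\R^r$, modulo dissections, isometries, cones of lower dimension and cones that
contain a line. Thus $\Sph_0=\z$ and $\Sph_2=\R/\pi\z$. If $P$ is convex and $C_F\subset F^\perp$
is its cone along a face $F$, put
\[
\Psi_q(P):=\sum_{\dim F=q}\vol(F)\otimes [C_F]\in \R\otimes_\z\Sph_{n-q},
\qquad 1\le q\le n,\quad n-q \text{ even}.
\]
These maps extend additively to all polytopes and are invariant under scissors congruence.
The map $\Psi_n$ is the volume and $\Psi_{n-2}$ is Dehn's original invariant.

Sydler \cite{sydler} proved that these invariants classify polytopes in $\R^3$. With Jessen's
description of the image \cite{jessen1968}, this gives the exact sequence
\[
0\arr \PP^3/\text{prisms}\arr \R\otimes_\z\R/\pi\z\arr\Omega^1_{\R/\q}\arr 0,
\]
where $\PP^n$ is the scissors congruence group of $\R^n$. It is an infinitesimal relative of
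the Bloch--Wigner exact sequence; see \cite{cathelineau2007}. Jessen \cite{jessen1972} deduced
the classification in $\R^4$, and Dupont and Sah \cite{dupont-sah} gave a homological proof
of Sydler's theorem.

The generalized third problem of Hilbert asks whether volume and Dehn invariants classify
polytopes in every dimension \cite{hadwiger}, \cite{sah}, \cite{dupont2001}. Goncharov
\cite{goncharov} related it to mixed Tate motives over the dual numbers; see
\cite{cathelineau2003} and \cite{campbell-zakharevich} for the homological side. To our
knowledge it has not been decided in any dimension $n\geq 5$. Let $I$ be the unit interval.
We prove the following.

\begin{mainthm}
Let $P$ and $Q$ be polytopes in $\R^n$. They have the same volume and Dehn invariants if
and only if $P\times I^2\sim Q\times I^2$. If $n$ is even or $n=5$, this is equivalent to
$P\times I\sim Q\times I$. If $n=6$, it is equivalent to $P\sim Q$.
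\end{mainthm}

Sah's version of the Dehn invariants records the class of $F$ instead of its volume. It
determines the $\Psi_q$, so the theorem holds for that version too. We do not remove the
extra factors for odd $n\ge 5$ or for even $n\ge 8$. What remains of the problem is
exactly whether an interval can be cancelled from a product (Corollary \ref{reduction}).

The first step resembles the proof of the Bloch--Wigner theorem by Mirzaii and Mokari
\cite{mirzaii-mokari}. They pass to the stable linear group, write the unwanted part of
its homology in terms of the cycles ${\bf c}(g_1,\dots,g_n)$ of commuting diagonal
matrices, and split this part off. We do the same with the orthogonal groups, with
coefficients in exterior powers, and with commuting rotations. The result is that the Dehn
invariants are complete after multiplication by a cube of large dimension
(Theorem \ref{stable}).

Two more ingredients bring this dimension down to two. The first is that, up to
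translations, every element of weight at least two is a sum of right prisms
(Theorem \ref{prisms}). The second is a lift, from volumes to scissors congruence classes,
of the formula for the volume of a union of pyramids (Proposition \ref{euler}). Together
they produce an operator that undoes multiplication by $I$.

Several techniques are borrowed. The appearance of Hochschild homology goes back to
\cite{dupont-sah}. Computing stable twisted homology through a category of quadratic spaces
and their Gram matrices is the method of Djament and Vespa \cite{djament-vespa},
\cite{djament}. The coefficient system in Section \ref{sec-prisms} is of the kind introduced by
Ronan and Smith \cite{ronan-smith}, and Lemma \ref{opposite} is an easy case of the
connectivity of opposite geometries studied by Abramenko \cite{abramenko}.

Throughout, $V$ is a Euclidean vector space, of dimension $n$ unless stated otherwise, and
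$\det X$ is the top exterior power of $X$. Tensor and exterior powers are over $\R$ unless
another ring is indicated. All groups are discrete, and $\Omega^*$ means $\Omega^*_{\R/\q}$.

\section{Polytopes and Hadwiger invariants}

Let $\PP(V)$ be the abelian group generated by the convex polytopes in $V$, modulo
dissections, translations and polytopes of lower dimension. Let
$\PP^n:=\PP(\R^n)_{\Or(n)}$. By Zylev's theorem, $P\sim Q$ if and only if $[P]=[Q]$ in $\PP^n$
(see \cite{sah}).

It is convenient to write the invariants of $\PP(V)$ as words. Put
\[
W_r(V):=\bigoplus L_1\otimes\cdots\otimes L_r,
\]
the sum over all sequences of mutually orthogonal lines in $V$, and write
$[u_1|\dots|u_r]$ for $u_1\otimes\cdots\otimes u_r$. For $i<r$, let $\partial_i$ replace the
lines $L_i,L_{i+1}$ by the plane $L_i+L_{i+1}$, and the letters $u_i,u_{i+1}$ by
$u_i\wedge u_{i+1}\in\det(L_i+L_{i+1})$. Let
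$\partial[u_1|\dots|u_r]:=[u_1|\dots|u_{r-1}]\otimes u_r\in W_{r-1}(V)\otimes V$. Define
\[
C_r(V):=\bigcap_{i<r}\ker\partial_i,\qquad Z_r(V):=C_r(V)\cap\ker\partial,
\qquad Z_0(V)=C_0(V)=\R .
\]
Words with letters in two orthogonal subspaces are multiplied by the shuffle product,
without signs. This product preserves $C$, because the wedge of two letters from different
factors occurs twice with opposite signs. It preserves $Z$, because $\partial$ is a
derivation.

The space $Z_r(V)$ is the top homology of a complex $K_r(V)$. Its term of degree $p$ is
\[
\bigoplus\det X_1\otimes\cdots\otimes\det X_p\otimes\Lambda^{r-\dim X}(X^\perp),
\qquad X:=X_1+\dots+X_p,
\]
the sum over all sequences of mutually orthogonal non-zero subspaces. The differential is
the alternating sum of the wedge products of neighbouring factors. Put $q=n-r$ and
$U_i=(X_1+\dots+X_i)^\perp$. Up to a twist by $\det V$, the Hodge star identifies $K_r(V)$ with
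the complex
\begin{equation}\label{flags}
p\longmapsto\bigoplus_{V\supsetneq U_1\supsetneq\dots\supsetneq U_p}\Lambda^qU_p .
\end{equation}
For $q\geq1$ this is the augmented chain complex of the Tits building of $V$ with coefficients in
$U\mapsto \Lambda^qU$.

Let $P\subset V$ be a convex polytope of dimension $n$. For a flag of faces
$P=F_0\supset F_1\supset\dots\supset F_j$, with $F_i$ of codimension $i$, let $\nu_i$ be the outward
unit normal of $F_i$ in $F_{i-1}$. For a face $F$ of codimension $j$, and for $q\geq 1$, put
\[
c_F:=\sum_{F_j=F}[\nu_1|\dots|\nu_j]\in C_j(F^\perp),\qquad
[P]_q:=\sum_{\dim F=q}\vol(F)\,c_F .
\]
The coefficients of $[P]_q$ are the Hadwiger invariants of $P$. By Minkowski's relation
for the facets of each $(q+1)$-dimensional face, $[P]_q\in Z_{n-q}(V)$.

We will use the following additivity. For an affine subspace $A$ of codimension $j$,
consider the rule
\begin{equation}\label{additive}
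P\longmapsto [F]\otimes c_F\quad\text{if $P$ has a face $F$ spanning $A$},\qquad
P\longmapsto0\quad\text{otherwise}.
\end{equation}
Here $[F]$ lies in the group of polytopes of $A$ modulo dissections only. This rule is
additive under dissections of $P$. Indeed, the coefficient of each word is obtained by
taking signed facets $j$ times, and taking the signed facet in a given hyperplane is additive.

\begin{thm}\label{hadwiger}
{\rm (i)} The homology of $K_r(V)$ vanishes outside degree $r$.
\par{\rm (ii)} The map $\PP(V)\arr\bigoplus_{q=1}^nZ_{n-q}(V)$, $[P]\mapsto([P]_q)_q$, is an
isomorphism.
\end{thm}
\begin{proof}
Injectivity in (ii) is the theorem of Jessen--Thorup \cite{jessen-thorup} and Sah \cite{sah}.
The other statements are due to Dupont \cite{dupont1982} and Morelli \cite{morelli}. We
recall a proof.

If $q<0$, the complex is zero. If $q=0<n$, it is the augmented chain complex of a cone. The case
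$q=n$ is clear. So let $1\le q<n$. By the Solomon--Tits theorem, (\ref{flags}) is
quasi-isomorphic to the complex $G_q(V)=\bigoplus_U\St(V/U)\otimes\Lambda^qU$, where $\St$ is
the Steinberg module and $U$ contributes in degree $\dim V/U$.

Fix a line $L$. The terms with $U\supset L$ form a subcomplex, which is an extension of
$G_q(V/L)$ by $L\otimes G_{q-1}(V/L)$. If $U\not\supset L$, then adjoining $L$ to apartments
gives $\St(V/U)=\bigoplus_H\St(H/U)$, where $H$ runs over the hyperplanes containing $U$ but not
$L$. Hence the quotient of $G_q(V)$ by $L\otimes G_{q-1}(V/L)$ is the cone of the projection
$\bigoplus_{H\not\supset L}G_q(H)\arr G_q(V/L)$, which is an isomorphism on each summand. This
proves (i) by induction on $n$, and gives an exact sequence
\[
0\arr Z_r(L^\perp)\arr Z_r(V)\arr\bigoplus_{H\not\supset L}Z_{r-1}(H)\arr Z_{r-1}(L^\perp)\arr0 .
\]
By induction, the first term is realized by prisms in the direction $L$. The kernel of
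the last map is realized by the columns lying between a polytope parallel to $H$ and its
projection to $L^\perp$. So $P\mapsto[P]_q$ is onto $Z_r(V)$. Dilations by positive integers
separate the different values of $q$, and (ii) follows.
\end{proof}

We write $\PP_q(V):=Z_{n-q}(V)$ and call it the part of weight $q$. Dilation by $\lambda>0$
acts on it as $\lambda^q$. Put
\[
\PP_q^n:=\PP_q(\R^n)_{\Or(n)},\qquad\PP_q:=\bigoplus_n\PP_q^n .
\]
Since $-1$ acts on $Z_r$ as $(-1)^r$, we have $\PP^n_q=0$ when $n-q$ is odd.

A flag of faces of an orthogonal product is a shuffle of two flags. Flags that end in a
vertex of one factor cancel in pairs. Hence
$[P\times Q]_q=\sum_{a+b=q}[P]_a\cdot[Q]_b$, with $a,b\geq 1$. Thus $\bigoplus_q\PP_q$ is a
commutative $\R$-algebra, without unit. Let $\iota\in\PP^1_1$ be the class of $I$. It is the empty word, so
multiplication by $\iota$ is induced by the inclusion $Z_r(V)\subset Z_r(V\oplus\R)$.

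\section{Stable homology of the orthogonal groups}

Let $\EE$ be the category of Euclidean spaces and linear isometric embeddings. For a
functor $\FF$ from $\EE$ to complexes, let $\Gamma\FF$ be its homotopy colimit and let
$H_*(\FF)$ be the homology of $\Gamma\FF$. If $\FF$ takes values in vector spaces, then
\[
H_0(\FF)=\varinjlim_n\FF(\R^n)_{\Or(n)},
\]
and there are natural maps $H_*(\Or(n),\FF(\R^n))\arr H_*(\FF)$. A natural pairing
$\FF(V)\otimes\FF'(V')\arr\FF''(V\oplus V')$ induces a product
$\Gamma\FF\otimes\Gamma\FF'\arr\Gamma\FF''$.

For $k=\q$ or $\R$, let $T_k^r(V)$ be the $r$-th tensor power of $V$ over $k$, and let
$k^e:=k\otimes_\q k$. We use the last notation for $k=\C$ as well.

\begin{prp}\label{tensor}
{\rm (i)} The inner product induces quasi-isomorphisms $\Gamma T^2_\q\simeq\R$ and
$\Gamma T^2_\R\simeq\R\Lt_{\R^e}\R$. In particular $H_*(T^2_\R)=\Omega^*$.
\par{\rm (ii)} For $k=\q$ or $\R$, the product map
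\[
\bigoplus(\Gamma T_k^2)^{\otimes_k\,r/2}\arr\Gamma T^r_k
\]
is a quasi-isomorphism. The sum is over the partitions of $\{1,\dots,r\}$ into pairs, and is
zero for odd $r$.
\end{prp}
\begin{proof}
For a finite dimensional real vector space $X$, let $M(X)$ be the additive monoid of
positive semidefinite forms on $X^*$. An element of $V\otimes X$ is a linear map $X^*\arr V$,
and so has a Gram form $\gamma\in M(X)$. The elements with Gram form $\gamma$ are the isometric
embeddings of $X^*/\mathrm{rad}(\gamma)$ in $V$. Hence $V\mapsto\q[V\otimes X]$ is a sum of
representable functors indexed by $M(X)$, and
\[
\Gamma\,\q[-\otimes X]\simeq\q[M(X)] .
\]
This is natural in $X$, and carries orthogonal sums to addition in $M(X)$.

Take for $X$ the nerve $X_\bullet$ of the additive group $\R^r$. Then $V\otimes X_\bullet$ is the
nerve of $V^r$, and we obtain a multiplicative spectral sequence
\[
H_p\big(V\mapsto\Lambda^j_\q(V^r)\big)\Rightarrow H_{p+j}(M(X_\bullet),\q).
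\]
The simplicial commutative monoid $M(X_\bullet)$ is connected, so it is weakly equivalent to
its degreewise group completion \cite{quillen}. That completion is the simplicial vector
space of symmetric tensors in $X_\bullet\otimes X_\bullet$. By the Eilenberg--Zilber theorem its only
homotopy group is $\pi_2=\Lambda^2(\R^r)$. Therefore
\[
H_*(M(X_\bullet),\q)=\mathrm{Sym}_\q\Big(\bigoplus_{i<j}\R\Big),
\]
with generators in degree two. The diagonal matrix with entries $\lambda_1,\dots,\lambda_r$ acts
on the summand $(i,j)$ as $\lambda_i\lambda_j$.

Now take the eigenspace on which the rational diagonal matrices act by
$\lambda_1\cdots\lambda_r$. In the spectral sequence this leaves only $H_p(T^r_\q)$, in the row
$j=r$. In the abutment it leaves, in degree $r$, one copy of $\R^{\otimes_\q r/2}$ for each
partition into pairs. This proves (ii) for $k=\q$. It also shows that $\Gamma T^2_\q\simeq\R$,
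where $\lambda\otimes\mu\in\R^e$ acts as $\lambda\mu$. The inner product is a non-zero linear
form on this line, hence an isomorphism.

Finally, $T^r_\q(V)$ is a free module over $R=\R^{\otimes_\q r}$, and
$T^r_\R=T^r_\q\otimes_R\R$. So the statements for $k=\R$ follow by derived base change. The
equality $\Tor_*^{\R^e}(\R,\R)=\Omega^*$ is the Hochschild--Kostant--Rosenberg theorem.
\end{proof}

For commuting elements $g_1,\dots,g_i$ of a group we use, as in \cite{mirzaii-mokari}, the
cycle ${\bf c}(g_1,\dots,g_i)=\sum_\sigma\mathrm{sign}(\sigma)[g_{\sigma(1)}|\dots|g_{\sigma(i)}]$. Its class
is the Pontryagin product of the classes of the $g_j$.

\begin{lem}\label{rotations}
The map $H_*(\Or(2),\det\R^2)\arr H_*(\Lambda^2)$ is surjective.
\end{lem}
\begin{proof}
As $\Lambda^2$ is a natural summand of $T^2_\R$, it is enough to show that
$H_*(G,T_\R^2(\C))\arr H_*(T^2_\R)$ is surjective, where $G=\SO(2)$ is the unit circle acting on
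$\C$. Identify $T^2_\q(\C)$ with the ring $\C^e$ by $z\otimes w\mapsto z\otimes\bar w$. Then $g\in G$
acts as multiplication by $g\otimes g^{-1}$. The inner product becomes the multiplication
$\C^e\arr\C$ followed by the real part. So our map is induced by
\[
(\q\Lt_{\q[G]}\C^e)\Lt_{\R^e}\R\longrightarrow\C\Lt_{\R^e}\R
\overset{\mathrm{Re}}{\longrightarrow}\R\Lt_{\R^e}\R .
\]
The ring $\C^e\otimes_{\R^e}\R=\C\otimes_\R\C$ has a direct factor $\C$ on which $G$ acts
trivially. On this factor the first arrow is the change of rings
\[
H_*(G,\C)=\Tor_*^{\q[G]}(\q,\C)\longrightarrow\Tor_*^{\C^e}(\C,\C)=\C\otimes\Omega^* .
\]
It is a map of $\C$-algebras and sends the class of $g$ to $\pm dg/g$. Hence, for $a\in\C$,
\[
{\bf c}(g_1,\dots,g_i)\otimes a\longmapsto
\pm\mathrm{Re}\Big(a\,\frac{dg_1}{g_1}\wedge\dots\wedge\frac{dg_i}{g_i}\Big).
\]
For $g=(1+t\sqrt{-1})/(1-t\sqrt{-1})$ with $t\in\R$, we have $dg/g=2\sqrt{-1}\,dt/(1+t^2)$. So these
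forms span $\Omega^i$.
\end{proof}

\begin{thm}\label{stable}
The map $H_0(Z_r)\arr H_0(C_r)$ is injective. Consequently, if $x\in\PP^n_q$ and
$\Psi_q(x)=0$, then $\iota^Nx=0$ for some $N$.
\end{thm}
\begin{proof}
We work with functors from $\EE$ to the derived $\infty$-category of $\R$, carrying an
extra grading by $r\ge0$. They form a symmetric monoidal category under Day convolution $\ast$
\cite[2.2.6]{lurie}, whose unit is the constant functor $\R$. The functor $\Gamma$ preserves
colimits and tensor products. Consider the commutative algebras
\[
\Delta(V):=\bigoplus_{X\subset V}\det X\,[\dim X],\qquad
\Lambda(V):=\bigoplus_r\Lambda^rV[r],
\]
graded by $\dim X$ and by $r$, with the wedge product. Both are augmented by their part of
grade zero, and there is an evident map $\Delta\arr\Lambda$.

The part of grade $r$ of $\Delta$ is the left Kan extension of the $\Or(r)$-module $\det\R^r[r]$. So
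its image under $\Gamma$ computes $H_{*-r}(\Or(r),\det\R^r)$. Moreover
\[
(\Delta\ast\FF)(V)=\bigoplus_{X\subset V}\det X\,[\dim X]\otimes\FF(X^\perp),
\]
as one checks for representable $\FF$. Therefore the normalized bar complex of the relative
tensor product $\R\otimes_\Delta\Lambda$ is, in grade $r$, the complex $K_r[r]$. By Theorem
\ref{hadwiger} it is equivalent to $Z_r[2r]$. The bar complex of $\R\otimes_\Delta\R$ is the quotient
of $K_r[r]$ in which only the terms with $\dim X=r$ are kept. By the Solomon--Tits theorem it is
equivalent to $C_r[2r]$. The augmentation of $\Lambda$ induces the inclusion $Z_r\subset C_r$.

Put $\bA:=\Gamma\Delta$ and $\bB:=\Gamma\Lambda$. To prove the first claim it suffices to show that
\begin{equation}\label{split}
\R\otimes_\bA\bB\longrightarrow\R\otimes_\bA\R
\end{equation}
has a left inverse. Take coinvariants for the sign action of the symmetric group in
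Proposition \ref{tensor}(ii). We find that $H_*(\bB)$ is the free graded commutative algebra on
its part of grade two. By Lemma \ref{rotations}, a basis of that part lifts to $H_*(\bA)$. Let
$\bY$ be the free commutative algebra on these lifts. As we are in characteristic zero,
the composite $\bY\arr\bA\arr\bB$ is an equivalence.

Put $\bA':=\bA\otimes_\bY\R$. Then $\bA'\otimes_\bA\bB\simeq\R\otimes_\bY\bB\simeq\R$, and hence
\[
\R\otimes_\bA\bB\simeq\R\otimes_{\bA'}(\bA'\otimes_\bA\bB)\simeq\R\otimes_{\bA'}\R .
\]
This equivalence is the composite of (\ref{split}) with
$\R\otimes_\bA\R\arr\R\otimes_{\bA'}\R$. The first claim follows.

Let $r=n-q$. We have $H_0(Z_r)=\varinjlim_N\PP^{n+N}_{q+N}$, the limit being taken along
$\iota$. Since $C_r(V)=\bigoplus_{\dim X=r}C_r(X)$, we also have $H_0(C_r)=C_r(\R^r)_{\Or(r)}$.
To a convex cone in $\R^r$ assign the sum of the words $[\nu_1|\dots|\nu_r]$ of its flags of faces. This is
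additive, as in (\ref{additive}), and it vanishes on cones containing a line. So it defines a
map $\R\otimes_\z\Sph_r\arr H_0(C_r)$, which sends $\Psi_q(P)$ to the class of $[P]_q$. This gives
the second claim.
\end{proof}

\section{The pyramid formula}

Let $S[u_1|\dots|u_r]:=(-1)^r[u_r|\dots|u_1]$ be the antipode of the shuffle algebra. For
$r>0$ it satisfies
\begin{equation}\label{antipode}
\sum_{j=0}^rS[u_1|\dots|u_j]\cdot[u_{j+1}|\dots|u_r]=0=
\sum_{j=0}^r[u_1|\dots|u_j]\cdot S[u_{j+1}|\dots|u_r].
\end{equation}
For $x\in V$ and $j\ge1$, define a linear map $\pi(-,x):W_j(V)\arr W_{j-1}(V)$ by
\[
\pi([u_1|\dots|u_j],x):=\sum_{i=1}^j\lan x,u_i\ran\,[u_1|\dots|u_{i-1}]\cdot S[u_{i+1}|\dots|u_j].
\]
It is linear in $x$, and depends only on the projection of $x$ to the span of the letters.

\begin{lem}\label{pi}
If $X\subset V$ has dimension $j\geq1$ and $c\in C_j(X)$, then $\pi(c,x)\in Z_{j-1}(X)=\PP_1(X)$.
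\end{lem}
\begin{proof}
Fix $i$, and decompose $c$ according to the span $X'$ of the first $i-1$ letters, the line
$L$ of the $i$-th letter, and the span $X''$ of the remaining letters. Each component lies in
$C_{i-1}(X')\otimes L\otimes C_{j-i}(X'')$. Since $S$ and the shuffle product preserve $C$, we get
$\pi(c,x)\in C_{j-1}(X)$.

Next, $\partial$ is a derivation and
$\partial S[u_{i+1}|\dots|u_j]=-S[u_{i+2}|\dots|u_j]\otimes u_{i+1}$. So
$\partial\pi([u_1|\dots|u_j],x)$ equals
\[
\sum_{i=1}^{j-1}[u_1|\dots|u_{i-1}]\cdot S[u_{i+2}|\dots|u_j]\otimes
\big(\lan x,u_{i+1}\ran u_i-\lan x,u_i\ran u_{i+1}\big).
\]
The last factor is a linear function of $u_i\wedge u_{i+1}$. Thus the $i$-th term factors
through $\partial_i$, and it vanishes on $c$.
\end{proof}

For a face $F$ of $P$, let $x_F$ be any point of $F$. The element $\pi(c_F,x_F)$ does not depend
on this choice. We regard $F$ as a polytope in its own direction space, and set $[F]_q=0$ if $\dim F<q$.

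\begin{prp}\label{euler}
Let $P\subset V$ be a convex polytope of dimension $n$, let $v\in V$ and let $q\ge2$. Then, in
$\PP_q(V)$,
\[
\sum_{F\ne P}\pi(c_F,x_F)\cdot[F]_{q-1}=q\,[P]_q,\qquad
\sum_{F\ne P}\pi(c_F,v)\cdot[F]_{q-1}=0 .
\]
\end{prp}
\begin{proof}
Put $r=n-q$ and consider the flags $P=F_0\supset\dots\supset F_{r+1}$. For $j\geq i$ the number
$h_i:=\lan x_{F_j},\nu_i\ran$ is independent of $j$. The first sum equals the sum over all these
flags of
\[
\vol(F_{r+1})\sum_{1\le i\le j\le r+1}h_i\,[\nu_1|\dots|\nu_{i-1}]\cdot
S[\nu_{i+1}|\dots|\nu_j]\cdot[\nu_{j+1}|\dots|\nu_{r+1}].
\]
By (\ref{antipode}), the sum over $j$ vanishes unless $i=r+1$. What remains is
$\vol(F_{r+1})h_{r+1}[\nu_1|\dots|\nu_r]$. For fixed $F_r$, the sum of the numbers
$\vol(F_{r+1})h_{r+1}$ is $q\,\vol(F_r)$, by the formula for the volume of a pyramid. This proves the
first identity. The second is the difference of the first for $P+v$ and for $P$.
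\end{proof}

\section{Prisms and the building of type $D_n$}\label{sec-prisms}

In this section we show that $\PP_q(V)$ is generated by right prisms when $q\geq2$. The main
case is $q=2$, where we use that $\Lambda^2V$ is a unipotent radical in a split orthogonal group.

Let $n\geq4$ and let $T$ be the Tits building of $V$. Put $\FF(L):=L\wedge V$ for a line $L$, and
$\FF(X):=\Lambda^2X$ for $\dim X\ge2$. For a simplex $\tau$ of $T$, let $\FF(\tau)\subset\Lambda^2V$ be the
intersection of the spaces attached to its vertices. This is a coefficient system on $T$.

Give $V\oplus V^*$ its split quadratic form, and let $\mathcal{B}$ be the associated building of type
$D_n$. Its vertices are the totally isotropic subspaces of dimensions $1,\dots,n-2$ and $n$.
Write $X^\circ\subset V^*$ for the annihilator of $X\subset V$. The vertices adjacent to $V^*$ are the
spaces $L\oplus L^\circ$, for lines $L$, and the spaces $X^\circ$, for $2\le\dim X<n$. So the closed star of
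$V^*$ is the cone on $T$.

The additive group $A:=\Lambda^2V$ acts by $\omega(v,f)=(v+f\lrcorner\,\omega,f)$. It permutes
simply transitively the Lagrangians transversal to $V$. Let $Y\subset\mathcal{B}$ be the union of the
closed stars of these Lagrangians. The $A$-invariant assignment $J\mapsto V\cap J^\perp$ separates the vertices
of the star of $V^*$, so this star is a strict fundamental domain for $A$ on $Y$. The stabilizer of
$V^*$ is trivial. The stabilizer of a simplex $\tau$ of $T$ is $\FF(\tau)$.

\begin{lem}\label{opposite}
The reduced homology of $Y$ vanishes in degrees $\le n-2$.
\end{lem}
\begin{proof}
The chambers of $Y$ are the real points of a Zariski open subset of the flag variety of
$\SO(V\oplus V^*)$. The chambers containing a given panel form a projective line. So if one of them is in $Y$,
then all but finitely many are. It follows that, from a chamber $d$ of $Y$, there are
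galleries in $Y$ of every reduced type. Thus $Y$ has chambers at every Weyl distance from $d$.

The unipotent radical $U$ of the stabilizer of $d$ is an affine space, and it acts transitively on the
chambers at a given Weyl distance from $d$. Fix an apartment $\Sigma$ containing $d$. For each
chamber $e$ of $\Sigma$, the condition $ue\in Y$ therefore defines a non-empty Zariski open subset of $U$. Hence so does
the condition $u\Sigma\subset Y$. As $U$ parametrizes the open cell of chambers opposite to $d$, we
conclude that for all $c$ in a dense open subset of the flag variety, $c$ is opposite to $d$ and the apartment
$\Sigma(c,d)$ lies in $Y$.

A cycle in $Y$ is supported on finitely many chambers $d_1,\dots,d_m$. Choose a real chamber $c$ that works
for all of them. The union of the apartments $\Sigma(c,d_i)$ contains, with each of its
chambers, every minimal gallery from $c$ to that chamber. So ordering its chambers by distance from $c$ is a
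shelling, as in the proof of the Solomon--Tits theorem. This union is therefore
homotopy equivalent to a wedge of spheres of dimension $n-1$. A reduced cycle of lower degree bounds in it.
\end{proof}

\begin{lem}\label{sheaf}
$H_p(T,\FF)=0$ for $1\le p\le n-3$.
\end{lem}
\begin{proof}
Consider the spectral sequence
\[
E^1_{p,j}=\bigoplus_{\dim\tau=p}\Lambda^j_\q A_\tau\Rightarrow H^A_{p+j}(Y,\q),
\]
where $\tau$ runs over the simplices of the fundamental domain and $A_\tau$ is the stabilizer.
Simplices containing $V^*$ do not contribute to the row $j=1$, so $E^2_{p,1}=H_p(T,\FF)$.

The similitude $(v,f)\mapsto(2v,f)$ preserves $Y$, fixes the fundamental domain and acts on $A$
as multiplication by $2$. It acts on the $j$-th row as $2^j$. So the spectral sequence degenerates at
$E^2$, and $E^2_{p,1}$ is the eigenspace of $H^A_{p+1}(Y,\q)$ for the eigenvalue $2$. If $p+1\le n-2$, then
$H^A_{p+1}(Y,\q)=\Lambda_\q^{p+1}A$ by Lemma \ref{opposite}, and the only eigenvalue on this
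space is $2^{p+1}$.
\end{proof}

\begin{thm}\label{prisms}
Let $q\geq2$ and let $V$ be any Euclidean space. The group $\PP_q(V)$ is generated by the classes
$[I'\times Q]_q$, where $I'$ is a unit segment and $Q$ is a convex polytope in the hyperplane orthogonal to it. In
particular $\PP_q=\iota\,\PP_{q-1}$.
\end{thm}
\begin{proof}
By Theorem \ref{hadwiger}, the claim is that $Z_{n-q}(V)=\sum_LZ_{n-q}(L^\perp)$, where $L$ runs
over the lines of $V$. By Proposition \ref{euler}, $\PP_q(V)$ is spanned by the products
$\PP_1(X)\cdot\PP_{q-1}(X^\perp)$. So by induction on $q$ we may assume that $q=2$. If $n\le3$, then one of $X$
and $X^\perp$ is a line, and we are done. Let $n\geq4$.

By (\ref{flags}), an element $z\in Z_{n-2}(V)$ is a cycle of degree $n-3$ on $T$ with
coefficients in $\FF$, supported on flags that have no line as a vertex. By Lemma \ref{sheaf}
it is the boundary of a chain of degree $n-2$. Write this chain as $\sum_LL\ast z_L$, where
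$z_L$ is a chain on flags of subspaces properly containing $L$. If $d$ is the simplicial differential, then
\[
z=\sum_Lz_L-\sum_LL\ast dz_L .
\]
Comparing the simplices that have $L$ as a vertex gives $dz_L=0$, and so $z=\sum_Lz_L$. A cycle
supported on subspaces containing $L$ corresponds to words with letters in $L^\perp$. Thus
$z_L\in Z_{n-2}(L^\perp)$.
\end{proof}

\section{Hilbert's third problem}

Put $N_q:=\ker(\iota:\PP_q\arr\PP_{q+1})$ and $N_q^n:=N_q\cap\PP_q^n$.

\begin{prp}\label{cancel}
For $q\ge2$ we have $N_q=\PP_1\cdot N_{q-1}$. Moreover $N_q=0$ for $q\geq3$.
\end{prp}
\begin{proof}
Clearly $\PP_1\cdot N_{q-1}\subset N_q$. Let $\overline{\PP}_q:=\PP_q/\PP_1\cdot N_{q-1}$. By
Theorem \ref{prisms} there is a well defined bilinear map
\[
\star:\PP_1\times\PP_q\arr\overline{\PP}_q,\qquad x\star(\iota y):=xy .
\]
Note that $\iota\star y$ is the class of $y$. For a convex polytope $P\subset V$ of dimension $n$ and $v\in V$,
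use Lemma \ref{pi} to define
\[
D(P):=\sum_{F\neq P}\pi(c_F,x_F)\star[F]_q,\qquad
\delta(P,v):=\sum_{F\neq P}\pi(c_F,v)\star[F]_q .
\]
By (\ref{additive}), both are additive under dissections of $P$. The map $D$ is invariant under
$\Or(V)$, and
\[
D(P+v)=D(P)+\delta(P,v).
\]

We claim that $\delta=0$. The map $\delta(-,v)$ is invariant under translations and satisfies
$\delta(2P,v)=2^q\delta(P,v)$. So it factors through $\PP_q(V)$. By Theorem \ref{prisms} it is
enough to treat a right prism $P=[0,\nu]\times Q$, where $\nu$ is a unit vector and $Q\subset\nu^\perp$.
Its proper faces are of two kinds:
\begin{itemize}
\item[(a)] the faces $[0,\nu]\times F$, with $F\neq Q$. Such a face has the word $c_F$ and the class
$\iota[F]_{q-1}$ in weight $q$;
\item[(b)] the faces $\{\nu\}\times F$ and $\{0\}\times F$, with $F$ any face of $Q$. They have the words
$[\nu]\cdot c_F$ and $-[\nu]\cdot c_F$, and both have the class $[F]_q$.
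\end{itemize}
The faces (a) contribute $\sum_{F\ne Q}\pi(c_F,v)\cdot[F]_{q-1}$ to $\delta(P,v)$. This is zero by
Proposition \ref{euler}, applied to $Q$ and the projection of $v$ to $\nu^\perp$. The faces (b) cancel in
pairs. The claim is proved, and so $D$ defines a homomorphism $\PP^n\arr\overline{\PP}_q$.

Now we evaluate $D$ on the same prism. By Proposition \ref{euler}, the faces (a) contribute
$q[Q]_q$. A pair of faces (b) contributes
\[
\big(\pi([\nu]\cdot c_F,\,x_F+\nu)-\pi([\nu]\cdot c_F,\,x_F)\big)\star[F]_q
=\pi([\nu]\cdot c_F,\,\nu)\star[F]_q .
\]
Since $\nu$ is orthogonal to the letters of $c_F$, the second identity in (\ref{antipode})
gives $\pi([\nu]\cdot c_F,\nu)=0$ for $F\neq Q$. For $F=Q$ we get $\pi([\nu],\nu)=\iota$.
Therefore
\[
D(I\times Q)=(q+1)[Q]_q\quad\text{in }\overline{\PP}_q .
\]
So an element of $\PP_q$ killed by $\iota$ vanishes in $\overline{\PP}_q$. This proves the first statement.

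Finally, $\PP_1\cdot\PP_1\subset\PP_2=\iota\PP_1$ by Theorem \ref{prisms}. Hence
\[
N_3=\PP_1\cdot\PP_1\cdot N_1\subset\PP_1\cdot\iota N_1=0,
\]
and $N_q=0$ for $q>3$ follows by induction.
\end{proof}

We can now prove the theorem stated in the introduction.

\begin{thm}\label{main}
Let $P$ and $Q$ be polytopes in $\R^n$. They have the same volume and Dehn invariants if
and only if $P\times I^2\sim Q\times I^2$. If $n$ is even or $n=5$, this is equivalent to
$P\times I\sim Q\times I$. If $n=6$, it is equivalent to $P\sim Q$.
\end{thm}
\begin{proof}
We have $\Psi_{q+1}(P\times I)=\Psi_q(P)$. Indeed, for convex $P$ the faces $F\times I$ give
$\Psi_q(P)$, and the cones along $F\times\{0\}$ and $F\times\{1\}$ add up to a cone
containing a line. So each of the stated congruences implies that the invariants agree.

Conversely, assume that the invariants agree. Write $[P]-[Q]=\sum_qx_q$ with $x_q\in\PP^n_q$ and
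$n-q$ even. Since $\Psi_q$ is homogeneous of degree $q$, we have $\Psi_q(x_q)=0$. By Theorem
\ref{stable}, each $x_q$ is killed by a power of $\iota$. By Proposition \ref{cancel}, $\iota$ is
injective in weights $\geq3$. Hence
\[
x_q=0\ \ (q\geq3),\qquad\iota x_2=0,\qquad\iota^2x_1=0 .
\]
Thus $P\times I^2\sim Q\times I^2$. If $n$ is even, then $x_1=0$, and so $P\times I\sim Q\times I$.

For even $n$, Proposition \ref{cancel} also gives
\begin{equation}\label{kernel}
x_2\in N_2^n=\sum_{a\text{ odd},\ a\le n-3}\PP_1^{n-a}\cdot N_1^a .
\end{equation}
The term $a=n-1$ is omitted because it equals $\iota N_1^{n-1}=0$. By the first paragraph, the elements of $N_1^a$ have zero
volume and Dehn invariants. So $N^1_1=0$, and $N_1^3=0$ by Sydler's theorem that these invariants
classify polytopes in $\R^3$ \cite{sydler}. For $n=6$ it follows that $x_2=0$, that is, $P\sim Q$. For $n=5$, apply the
case $n=6$ to $P\times I$ and $Q\times I$.
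\end{proof}

\begin{cor}\label{reduction}
{\rm (i)} In every dimension, $\Psi_q$ is injective on $\PP_q^n$ for $q\geq3$.
\par{\rm (ii)} Let $n$ be even. If volume and Dehn invariants classify polytopes in all odd dimensions
$\le n-3$, then they do so in dimension $n$.
\par{\rm (iii)} They classify polytopes in all dimensions if and only if $P\times I\sim Q\times I$
implies $P\sim Q$ for all polytopes $P,Q$ of the same odd dimension.
\end{cor}
\begin{proof}
Part (i) was shown in the proof of Theorem \ref{main}, and (ii) follows from (\ref{kernel}). In (iii) the cancellation property
is necessary, because $P\times I$ determines the invariants of $P$. If it holds, then $N_1=0$. Hence $N_q=0$ for all $q$ by
Proposition \ref{cancel}, and Theorem \ref{stable} gives the classification.
\end{proof}

\begin{rem}
(i) Sydler's theorem was used only to know that $N_1^3=0$. For $n=4$, formula (\ref{kernel})
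gives Jessen's theorem \cite{jessen1972} without it.
\par(ii) The first group that our arguments leave undetermined is $N_1^5$. By Theorem \ref{main} it is
the common kernel of the volume and the Dehn invariants on $\PP^5$. Its vanishing would
settle the problem in dimensions five and eight.
\end{rem}

\begin{thebibliography}{99}

\bibitem{abramenko} P. Abramenko, Twin buildings and applications to S-arithmetic groups.
Lecture Notes in Math. 1641, Springer, 1996.

\bibitem{campbell-zakharevich} J. Campbell, I. Zakharevich, Hilbert's third problem and a
conjecture of Goncharov. Adv. Math. 451 (2024).

\bibitem{cathelineau2003} J.-L. Cathelineau, Scissors congruences and the bar and cobar
constructions. J. Pure Appl. Algebra 181 (2003), 141--179.

\bibitem{cathelineau2007} J.-L. Cathelineau, The tangent complex to the Bloch--Suslin complex.
Bull. Soc. Math. France 135 (2007), 565--597.

\bibitem{djament} A. Djament, Sur l'homologie des groupes unitaires \`a coefficients
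polynomiaux. J. K-Theory 10 (2012), 87--139.

\bibitem{djament-vespa} A. Djament, C. Vespa, Sur l'homologie des groupes orthogonaux et
symplectiques \`a coefficients tordus. Ann. Sci. \'Ec. Norm. Sup\'er. 43 (2010), 395--459.

\bibitem{dupont1982} J. L. Dupont, Algebra of polytopes and homology of flag complexes.
Osaka J. Math. 19 (1982), 599--641.

\bibitem{dupont2001} J. L. Dupont, Scissors congruences, group homology and characteristic
classes. World Scientific, 2001.

\bibitem{dupont-sah} J. L. Dupont, C.-H. Sah, Homology of Euclidean groups of motions made
discrete and Euclidean scissors congruences. Acta Math. 164 (1990), 1--27.

\bibitem{goncharov} A. B. Goncharov, Euclidean scissor congruence groups and mixed Tate
motives over dual numbers. Math. Res. Lett. 11 (2004), 771--784.

\bibitem{hadwiger} H. Hadwiger, Vorlesungen \"uber Inhalt, Oberfl\"ache und Isoperimetrie.
Springer, 1957.

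\bibitem{jessen1968} B. Jessen, The algebra of polyhedra and the Dehn--Sydler theorem.
Math. Scand. 22 (1968), 241--256.

\bibitem{jessen1972} B. Jessen, Zur Algebra der Polytope. Nachr. Akad. Wiss. G\"ottingen
Math.-Phys. Kl. II (1972), 47--53.

\bibitem{jessen-thorup} B. Jessen, A. Thorup, The algebra of polytopes in affine spaces.
Math. Scand. 43 (1978), 211--240.

\bibitem{lurie} J. Lurie, Higher Algebra. 2017.

\bibitem{mirzaii-mokari} B. Mirzaii, F. Y. Mokari, Bloch--Wigner theorem over rings with many
units II. arXiv preprint, 2011.

\bibitem{morelli} R. Morelli, Translation scissors congruence. Adv. Math. 100 (1993), 1--27.

\bibitem{quillen} D. Quillen, On the group completion of a simplicial monoid. Appendix to
E. M. Friedlander, B. Mazur, Filtrations on the homology of algebraic varieties.
Mem. Amer. Math. Soc. 110 (1994), no. 529.

\bibitem{ronan-smith} M. A. Ronan, S. D. Smith, Sheaves on buildings and modular
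representations of Chevalley groups. J. Algebra 96 (1985), 319--346.

\bibitem{sah} C.-H. Sah, Hilbert's third problem: scissors congruence. Research Notes in
Math. 33, Pitman, 1979.

\bibitem{sydler} J.-P. Sydler, Conditions n\'ecessaires et suffisantes pour l'\'equivalence des
poly\`edres de l'espace euclidien \`a trois dimensions. Comment. Math. Helv. 40 (1965), 43--80.

\end{thebibliography}
\end{document}
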